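\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\uCF}{\underline{CF}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\st}{\mathrm{st}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Controlled simple homotopy theory for Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isomorphism in the compact Fukaya category of a Liouville manifold has trivial Whitehead torsion. Kim proved this for graded Lagrangians in Weinstein manifolds with vanishing first Chern class. We need no Weinstein structure and no condition on Chern or Maslov classes, and we allow any commutative coefficient ring. The proof replaces generation by Lefschetz thimbles with controlled topology. As an application, we determine the simple homotopy type of a Lagrangian which is isomorphic to a deformation retract of the ambient manifold and whose fundamental group injects.
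\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

Torsion is the invariant that separates homotopy equivalent lens spaces such as $L(7,1)$ and $L(7,2)$. Floer complexes have preferred bases, so one can ask whether an isomorphism in a Fukaya category may carry Whitehead torsion. Abouzaid--Kragh \cite{AK} showed that the torsion vanishes in cotangent bundles. Kim \cite[Theorem 1.5]{Kim} extended this to Maslov zero Lagrangians in Weinstein manifolds with $c_1=0$, which to our knowledge is the most general earlier result. That proof presents the manifold as a Lefschetz fibration \cite{GP} and resolves each Lagrangian by thimbles, which are simply connected.

A general Liouville manifold has no such presentation. For example, in each even dimension at least four there are connected Liouville domains $Y$ with disconnected boundary \cite{McDuff,MNW}. For a closed manifold $Q$, the product $T^*Q\times Y$ then has homology above the middle dimension, and so does $T^*Q\natural Y$ when the dimensions agree. In this paper we prove the vanishing theorem for all Liouville manifolds.

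Throughout, $X$ is the completion of a connected Liouville domain. A \emph{brane} is a closed, exact, oriented Lagrangian with a Spin structure. We write $\cF(X;R)$ for the $\Z/2$-graded Fukaya category of branes over a nonzero commutative ring $R$. Isomorphisms have even degree. We begin with two applications.

\begin{thm}[Theorem \ref{thm:lens}]
Let $K,L\subset X$ be branes diffeomorphic to lens spaces, whose inclusions induce isomorphisms on fundamental groups. If $K$ and $L$ are isomorphic in $\cF(X;\Q)$, then they are diffeomorphic.
\end{thm}

\begin{thm}[Theorem \ref{thm:she}]\label{thm:intro-she}
Let $K$ and $L$ be connected branes which are isomorphic in $\cF(X;\Z)$, and suppose that $L\hookrightarrow X$ is a homotopy equivalence. Then $\pi_1(K)\to\pi_1(X)$ is surjective with perfect kernel. If it is injective, then $K\hookrightarrow X\simeq L$ is a simple homotopy equivalence.
\end{thm}

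Theorem \ref{thm:intro-she} removes the Weinstein, Chern class and Maslov class hypotheses from \cite[Theorem 1.3]{Kim}. The injectivity hypothesis remains.

Both statements come from our main theorem. For twisted complexes $\cN,\cL$ of branes, let $\uCF(\cN,\cL)$ be the Floer complex lifted to the universal cover of $X$ \cite{AK,Kim}. It is a based complex over $R[\pi_1X]$. The group $\Wh_R$ below is defined in Section \ref{ssec:torsion}; for $R=\Z$ it is the usual Whitehead group.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro-main}
Let $X$ be any Liouville manifold and $R$ any nonzero commutative ring. Every isomorphism $\alpha\colon\cL_0\to\cL_1$ of twisted complexes over $\cF(X;R)$ is simple. That is, for every twisted complex $\cN$, the maps
\[
\uCF(\cN,\cL_0)\to\uCF(\cN,\cL_1),\qquad \uCF(\cL_1,\cN)\to\uCF(\cL_0,\cN)
\]
induced by $\alpha$ have zero torsion in $\Wh_R(\pi_1X)$.
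\end{thm}

Reducing gradings modulo $2$ recovers Kim's theorem. The theorem also implies that Wall's finiteness obstruction vanishes on the split-closure of the graded Fukaya category (Corollary \ref{cor:wall}). Compactness of the Lagrangians cannot be dropped: the statement is false for the wrapped Fukaya category (Remark \ref{rem:wrapped}).

\subsection{Controlled topology in Fukaya categories}

By work of Chapman, Ferry and Quinn \cite{Ferry,Quinn}, an equivalence whose homotopies move points by a sufficiently small distance is simple. The Liouville flow shrinks all actions to a size $\epsilon$ which is as small as we wish. This is not enough by itself, because the rescaled Lagrangians are geometrically wild and may bound long, thin strips of small area.

To obtain control, we embed a large compact part of $X$ in a torus $T$ by a map $\phi$ and pass to $X\times T^*T$. There we use a Hamiltonian $H$ with a narrow well of depth $c\gg\epsilon$ along $q=\phi(x)$. Below action $c/2$, its Floer complex is the original one. A $C^0$-small modification $H'$ of $H$ has \emph{walls} in $T$, which curves can cross in one direction only. A curve for $H'$ of small energy stays in the well and within a few cells of $T$, so it is short in $X$. An algebraic argument with two action scales then compares the complexes of $H$ and $H'$.

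Several ingredients have precedents. Localizing torsion by a Hamiltonian deformation is the idea of \cite{AK}, and the use of action filtrations to prove invariance of torsion goes back to \cite{Sullivan,AK}. Shrinking by the Liouville flow is used for sheaf quantization in \cite{NS}. Uniform bounds on the action shifts of $A_\infty$-operations are developed in \cite{BCS}, action functionals with an auxiliary parameter in \cite{BO}, and our walls resemble the open mapping arguments of \cite{BC}. For higher torsion of Lagrangians, which we do not study, see \cite{CP,AIS}.

\subsection{Organization of the paper}

Section 2 contains the algebra, ending with a vanishing criterion. Section 3 sets up the Floer complexes and proves two confinement lemmas. Section 4 verifies the criterion and proves the main theorem. Section 5 gives the applications.

\section{Whitehead torsion and controlled algebra}

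\subsection{Whitehead torsion}\label{ssec:torsion}

Let $G$ be a group and $\Lambda=R[G]$. We define $\Wh_R(G)$ as the cokernel of the assembly map
\[
H_1(BG;\mathbf K_R)\longrightarrow K_1(\Lambda),
\]
where $\mathbf K_R$ is the nonconnective $K$-theory spectrum. The image contains $G$ and the image of $K_1(R)$. If $R$ is regular Noetherian with $K_0(R)=\Z$, the Atiyah--Hirzebruch spectral sequence shows that these generate it. Thus for $R=\Z$, a field, or $\Z[z^{\pm1}]$, we have $\Wh_R(G)=K_1(\Lambda)/\langle R^\times,G\rangle$.

A \emph{based complex} is a $\Z/2$-graded complex of free $\Lambda$-modules with a finite homogeneous basis. We write $[d,f]$ for the graded commutator. If $k$ is a contraction, then $kdk$ is a contraction with square zero. For a contraction with $k^2=0$, the map $d+k$ is an involution, and we set
\[
\tau(C)=[\,d+k\colon C_{\rm odd}\to C_{\rm even}\,]\in\Wh_R(G).
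\]
This is independent of $k$. Indeed, let $B=\operatorname{im}d$. The maps $(y,y')\mapsto y+ky'$ and $(y,y')\mapsto ky+y'$ identify $B_{\rm odd}\oplus B_{\rm even}$ with $C_{\rm odd}$ and $C_{\rm even}$, and $d+k$ is the composite identification. Changing $k$ changes each map by a unipotent automorphism.

Choosing triangular contractions shows that $\tau$ is additive in based short exact sequences. The torsion of a homotopy equivalence is that of its cone, and the equivalence is \emph{simple} if this vanishes. Homotopy invariance and additivity under composition follow as usual. For $\Z$-graded complexes these are the classical notions \cite{Milnor}.

\subsection{Controlled isomorphisms}

Let $X_0$ be a compact connected Riemannian manifold with boundary, $G=\pi_1X_0$, and $\widetilde X_0$ its universal cover. A \emph{geometric module} is a finitely generated based $\Lambda$-module with an equivariant assignment of a \emph{position} in $\widetilde X_0$ to each translate of each basis element. These translates form an $R$-basis, and we call them \emph{generators}. A \emph{coefficient} of a $\Lambda$-linear map is a nonzero entry of its matrix in the generators. Its \emph{radius} is the distance between the positions of its input and output.

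We use the algebraic thin $h$-cobordism theorem, in the following special case: the trivial family of subgroups, and a lifted triangulation of $\widetilde X_0$ as control space.

\begin{thm}[{\cite[Section 2]{Bartels}, a consequence of \cite[Theorem 5.3]{BL}}]\label{thm:thin}
There is $r_0>0$ with the following property. If $A$ is an automorphism of a geometric module and all coefficients of $A$ and $A^{-1}$ have radius at most $r_0$, then $[A]=0$ in $\Wh_R(G)$.
\end{thm}

The conclusion also holds for an isomorphism $A\colon M\to M'$ with bound $r_0/2$. To see this, pair off the bases of $M'$ and $M$, and join the positions in each pair by a chain of points with steps at most $r_0/2$. Let $S$ be the geometric module on the intermediate points. Shifting along the chains gives a basis-preserving isomorphism $M'\oplus S\to M\oplus S$. Now apply the theorem to its composite with $A\oplus1$.

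We will only have control on coefficients that change the action by a small amount. The following category records this.

\begin{defn}
An object of $\cT$ is a sequence of geometric modules, indexed by large integers $\nu$, whose generators carry two $G$-invariant real \emph{levels} $\ell_1,\ell_2$. A morphism is a sequence of $\Lambda$-linear maps such that:
\begin{enumerate}
\item[(T1)] there is a constant $b$ such that no coefficient raises either level by more than $b$;
\item[(T2)] for each $a$, the largest radius of a coefficient which lowers both levels by at most $a$ tends to $0$ as $\nu\to\infty$.
\end{enumerate}
\end{defn}

If a product of two coefficients lowers both levels by at most $a$, then by (T1) each factor lowers them by at most $a+b$. So $\cT$ is an additive category. Deleting a $G$-invariant set of coefficients from a morphism gives a morphism. We usually omit $\nu$.

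\begin{proposition}\label{prop:T}
An isomorphism $A\colon M\to M'$ in $\cT$ has zero class in $\Wh_R(G)$ for large $\nu$. Hence a complex which is contractible in $\cT$ has zero torsion for large $\nu$.
\end{proposition}

\begin{proof}
Let $b>0$ satisfy (T1) for $A$ and $A^{-1}$, and let $\ell$ be one of the two levels. Let $p_i,p_i'$ be the coordinate projections onto the submodules $M_i,M_i'$ spanned by generators with $\ell\le ib$. Then $M'_{i-1}\subset AM_i\subset M'_{i+1}$. Put
\[
w_i=p'_{i+1}-p'_{i-1},\qquad f_i=p'_{i-1}+w_iAp_iA^{-1}w_i .
\]
The inclusions show that $w_i$ preserves $AM_i$, and hence that $f_i$ is a projection onto $AM_i$. For even $i<i'$ we have $f_{i'}f_i=f_i$ because the images are nested. We also have $f_if_{i'}=f_i$, because $f_i=f_ip'_{i+1}$ and $p'_{i+1}f_{i'}=p'_{i+1}$. Therefore the maps $g_i=f_i-f_{i-2}$, for even $i$, are orthogonal projections with sum $1$. Define
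\[
A_0=\sum_{i\text{ even}}g_iA(p_i-p_{i-2}).
\]
This is the map induced by $A$ on associated graded modules, and its inverse is $\sum(p_i-p_{i-2})A^{-1}g_i$. The automorphism $A_0^{-1}A$ is unipotent, so $[A_0]=[A]$.

The map $g_i$ involves only generators with $(i-3)b<\ell\le(i+1)b$. So $A_0^{\pm1}$ change $\ell$ by a bounded amount in either direction. Each of their coefficients is a sum of products of at most three coefficients of $A^{\pm1}$. Thus $A_0$ is an isomorphism in $\cT$. For the same reason, if $A^{\pm1}$ change the other level by a bounded amount, then so do $A_0^{\pm1}$.

Perform this construction for $\ell_1$ and then for $\ell_2$. By (T2), all coefficients of the resulting isomorphism and of its inverse have radius tending to zero, so Theorem \ref{thm:thin} applies. For the last assertion take $A=d+kdk$.
\end{proof}

\subsection{A vanishing criterion}

Consider sequences of geometric modules whose generators have a $G$-invariant \emph{action} $\cA$. Given positive numbers $\theta=\theta_\nu$, call a sequence of maps \emph{$\theta$-local} if it is a morphism of $\cT$ for $\ell_1=\ell_2=\cA/\theta$.

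\begin{proposition}\label{prop:criterion}
Let $0<\theta\le\epsilon$ and $\eta>0$ be sequences with $\epsilon/\eta\to0$. Let $C$ and $D$ be sequences of such based complexes, whose differentials do not raise action. Suppose that the generators of $C$ have action at most $\eta/2$, and write $D^{\le\eta}$ for the sublevel complex. Assume the following.
\begin{enumerate}
\item There are chain maps $\iota\colon C\to D$ and $\pi\colon D^{\le\eta}\to C$, and maps $h\colon D^{\le\eta}\to D$ and $h'\colon C\to C$, with $1-\iota\pi=[d,h]$ and $1-\pi\iota=[d,h']$. The maps $d_C,\iota,\pi,h,h'$ are $\theta$-local.
\item There is $k\colon D^{\le\eta}\to D$ with $[d,k]=1$, and both $d_D$ and $k$ are $\epsilon$-local.
\item For each $a$, the largest radius of a coefficient of $h$ whose input and output have actions within $a\epsilon$ of $\eta$ tends to $0$.
\end{enumerate}
Then $C$ is contractible and $\tau(C)=0$ for large $\nu$.
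\end{proposition}

\begin{proof}
Give $C$ the levels $(\cA/\theta,\cA/\epsilon)$. Let $D^\flat$ be $D^{\le\eta}$ with these levels, and let $D^\sharp$ be $D^{\le\eta}$ with the levels $(\eta/\theta,\cA/\epsilon)$. All three are complexes in $\cT$. A $\theta$-local map between $C$ and $D^\flat$, or from one of them to itself, is a morphism. The endomorphisms of $D^\sharp$ are exactly the $\epsilon$-local maps. The identity is a morphism $D^\sharp\to D^\flat$. We claim that
\[
F=(\iota,1)\colon C\oplus D^\sharp\longrightarrow D^\flat
\]
is a homotopy equivalence in $\cT$.

Let $b$ satisfy (T1) for all the given maps. Write $h=h_-+h_0+h_+$ according to whether the output has action in $(-\infty,\eta-b\epsilon]$, in $(\eta-b\epsilon,\eta]$, or in $(\eta,\infty)$. All three parts are $\theta$-local. By (3), $h_0$ and $h_+$ are also $\epsilon$-local. Set
\[
j=[d,h_+]=1-\iota\pi-[d,h_-+h_0].
\]
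The second expression shows that $j$ is a chain endomorphism of $D^{\le\eta}$. The first shows that it is $\epsilon$-local and vanishes on generators of action at most $\eta-b\theta$. So $j$ is a morphism $D^\flat\to D^\sharp$, and $j\iota=0$. For $F'=(\pi,j)\colon D^\flat\to C\oplus D^\sharp$ we get
\[
FF'=1-[d,h_-+h_0],\qquad F'F=\begin{pmatrix}\pi\iota&\pi\\0&j\end{pmatrix}.
\]
Since $\pi\iota\simeq1$, the claim follows once we show that $j\simeq1$ on $D^\sharp$. Consider the chain map
\[
\Phi=1-j-[d,h_0]=\iota\pi+[d,h_-].
\]
It is $\epsilon$-local by the first expression, and has image in $D^{\le\eta-b\epsilon}$ by the second. Hence $k\Phi$ is an endomorphism of $D^\sharp$, and $1-j=[d,h_0+k\Phi]$. This proves the claim.

By Proposition \ref{prop:T}, the cone of $F$ has zero torsion for large $\nu$. It contains the cone of the identity of $D^{\le\eta}$ as a based subcomplex, with quotient $C[1]$. The result follows.
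\end{proof}

\section{Floer complexes}

We use the standard analysis of exact Floer theory and twisted complexes \cite{Seidel}. Brane structures enter only through signs and the grading modulo $2$.

\subsection{Stabilized complexes}\label{ssec:setup}

Fix a brane $N$ and a twisted complex $\cL$ with summands $L_1,\dots,L_m$ and strictly triangular differential $\delta_\cL$. Assume that $N$ is transverse to each $L_i$. Choose Liouville domains $X_0\subset\operatorname{int}X_1$ with completion $X$, such that $X_0$ contains these branes and the supports of their Hamiltonian perturbations. Fix a compatible almost complex structure $J_0$ of contact type outside $X_0$, and put $G=\pi_1X$.

Let $T=\R^l/\Z^l$, where $l=0$ is allowed. Let $W=X\times T^*T$, with coordinates $(x,q,p)$ and Liouville form $\lambda_W=\lambda-p\,dq$. Let $J_\st$ be the complex structure for which $q+\sqrt{-1}\,p$ is holomorphic. Lengths are measured with $J_0\oplus J_\st$, and $\omega(X_H,\cdot)=dH$.

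An \emph{admissible Hamiltonian} is a function $H(t,x,q)$ which vanishes for $t\ge1/2$ and is independent of $x$ outside $X_1$. A \emph{path} is a $W^{1,2}$ map $\gamma\colon[0,1]\to W$ from $N\times T$ to some $L_i\times T$. Its \emph{defect} is $\|\dot\gamma-X_H\|_{L^2}$, and its action is
\[
\cA(\gamma)=\int\gamma^*\lambda_W+\int H\,dt+f_N(x(0))-f_{L_i}(x(1)),
\]
where $f_N,f_{L_i}$ are primitives of $\lambda$. A \emph{chord} is a path of defect zero. With this sign, opposite to that of \cite{Kim}, differentials lower action.

A \emph{curve} is a solution $w=(u,v)$ of Floer's equation on $\R\times[0,1]$, with input chord $\gamma_+$ at $s=+\infty$ and output chord $\gamma_-$ at $s=-\infty$. The component $u$, with values in $X$, has boundary on $N$ along $t=0$. Along $t=1$ it has boundary on the $L_i$, with punctures carrying inputs from $\cF(X;R)$. The component $v=(q,p)$ has boundary on the zero section and is smooth across the punctures. The Hamiltonian may depend on $s$. We choose the remaining data as follows.
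\begin{itemize}
\item The equation for $u$ has a further Hamiltonian perturbation $P$, supported in $X_0$ and within distance $1/4$ of the punctures. It is chosen consistently with $\cF(X;R)$ and independently of $H$.
\item The almost complex structure $J$ is periodic in $p$. For $t\ge1/2$, and outside $X_1$, it has the form $J^X\oplus J_\st$, with $J^X$ of contact type outside $X_1$. It is $C^0$-close to $J_0\oplus J_\st$ except within distance $1/4$ of the punctures.
\end{itemize}
Near the punctures the equations decouple, so colliding punctures produce the usual polygons of $\cF(X;R)$. The maximum principle keeps $u$ in $X_1$. The data descend to a compact torus in place of $T^*T$, and exactness excludes bubbling; this gives gradient bounds, and hence bounds on $p$. Thus the usual compactness and gluing theorems apply.

If the inputs at the punctures are $y_1,\dots,y_d$, the energy satisfies
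\begin{equation}\label{eq:energy}
E(w)\le\cA(\gamma_+)-\cA(\gamma_-)+\sum_i\cA(y_i)+\operatorname{curv}(P)+\int\sup_W|\partial_sH|\,ds\,dt .
\end{equation}
Here $\operatorname{curv}(P)$ is the integral of the supremum norm of the curvature of $P$. For bounded $d$, it is bounded independently of $H$ and $J$. There are no cross terms, since $H$ and $P$ have disjoint supports in the domain. The same inequality holds for the part of a curve cut off by a slice $\{s\}\times[0,1]$ that avoids the support of $P$.

By adding constants to the primitives of the summands $L_i$, we arrange that
\begin{equation}\label{eq:drop}
\sum_i\cA(y_i)+\operatorname{curv}(P)\le-1\quad\text{whenever $d\ge1$ and all $y_i$ occur in $\delta_\cL$.}
\end{equation}
Suppose the chords of action at most $\eta$ are nondegenerate. Counting curves with inputs from $\delta_\cL$, with $u$ lifted to $\widetilde X$, then defines a based complex $\uCF^{\le\eta}(H)$. Its differential lowers action. The position of a generator is the initial point of its lift to $\widetilde X$. The \emph{radius} of a curve is the distance between the positions of the two ends of a lift.

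Fix a bump function $\beta\ge0$ supported in $(0,1/2)$, with integral $1$.

\begin{defn}
Let $M$ be an even positive integer. The data $(H,J)$ are \emph{walled with spacing $1/M$} if there is $\mu>0$ such that, near each \emph{wall} $\{q_i=n/M\}$ with $n\in\Z$, we have $\partial H/\partial q_i=(-1)^n\mu\beta(t)$ and the projection to $(q_i,p_i)$ is $J$-holomorphic.
\end{defn}

Chords of a walled Hamiltonian avoid neighborhoods of the walls, since there $p_i(1)-p_i(0)=\mp\mu$. So every curve, near its ends, passes through the region where $t<1/2$, $x\in\operatorname{int}X_1$, and $q$ is away from the walls. In this region our conditions leave the data free to vary.

Regularity is therefore achieved in the usual way \cite{FHS,Seidel}. We perturb $J$ in this region, allowing exponential convergence to the Floer data on the ends. To handle curves that are stationary on an end, we also perturb the Hamiltonian term in this region, for $s$ near the punctures and near the intervals where $H$ varies. These perturbations are chosen last, and so small that they do not affect the estimates below.

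\subsection{Two confinement lemmas}

All curves that we use have a bounded number of punctures. Their Hamiltonians are independent of $s$ outside at most two \emph{transition intervals} of bounded length. Let $I\subset\R$ be the open $2$-neighborhood of the transition intervals and of the projection of the support of $P$. Its measure is bounded. Given $\kappa>0$, call $s$ \emph{good} if $s\notin I$ and the slice $w(s,\cdot)$ has defect at most $\kappa$. Otherwise call $s$ \emph{bad}. All sufficiently large $|s|$ are good.

From now on $b$ denotes a constant, which may grow from line to line. It depends on the measure of $I$ and on fixed data, but not on the parameters chosen in Section 4.

\begin{lemma}\label{lem:line}
If $E(w)\le\kappa^2$, there is $t_0\in(0,1/2)$ with $\int_{\rm bad}|\partial_sw(s,t_0)|\,ds\le b\kappa$.
\end{lemma}

\begin{proof}
Outside $I$, the integral of the squared defect is at most $bE(w)$. So the bad set has measure at most $b$. On $t\le1/2$, the energy density is comparable to $|\partial_sw|^2$. By Cauchy--Schwarz, the integral of $|\partial_sw|$ over $\{\text{bad}\}\times[0,1/2]$ is at most $b\sqrt{E(w)}$. Now average over $t$.
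\end{proof}

The constant uses no geometric bounds on the Lagrangians, which is essential later.

\begin{lemma}\label{lem:walls}
Suppose that a curve has walled data, of spacing at most $r$, over $[s_-,s_+]\times[0,1]$, where $s_\pm$ may be infinite. If $q_i$ oscillates by at most $r$ on each finite end slice, then it oscillates by at most $14r$ on the whole region.
\end{lemma}

\begin{proof}
Lift $q_i$ to $\R$. On the preimage of a neighborhood of the $n$th wall, Floer's equation says that $q_i+\sqrt{-1}\,\tilde p$ is holomorphic, where
\[
\tilde p=p_i+(-1)^n\mu\int_0^t\beta .
\]
We have $\tilde p=0$ on $t=0$, and $\tilde p=(-1)^n\mu$ on $t=1$. Take a regular value of $q_i$ near this wall which is not attained on the end slices or end chords. Its preimage is a compact one-manifold, transverse to the boundary. By the Cauchy--Riemann equations, $\tilde p$ is strictly monotone along each component. So each component is an arc from $t=0$ to $t=1$, and $q_i$ increases across it from left to right exactly when $n$ is even. Adjacent arcs would have opposite coorientations, so there is at most one arc. Thus, if the value is attained, the two ends lie on opposite sides of it, in an order determined by the parity of $n$.

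If the oscillation exceeded $14r$, the range of $q_i$ would contain an interval of length $4r$ missing both ends. This interval contains two consecutive walls in its interior. They impose opposite orders on the two ends, although each end lies on the same side of both. This is a contradiction.
\end{proof}

\subsection{Invariance}

Part (1) of the next lemma is proved in the graded case in \cite[Section 3]{AK} and \cite[Section 4.1]{Kim}.

\begin{lemma}\label{lem:invariance}
\begin{enumerate}
\item The continuation maps relating different auxiliary data for $\uCF(N,\cL)$, or Hamiltonian isotopic choices of $N$, are simple.
\item Let $H^z$, $z\in[0,1]$, be admissible. Suppose that each $H^z$ has finitely many chords of action at most $\eta$ and none of action $\eta$, and that these chords are nondegenerate for $z=0,1$. Then $\uCF^{\le\eta}(H^0)$ and $\uCF^{\le\eta}(H^1)$ are simple homotopy equivalent.
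\end{enumerate}
\end{lemma}

\begin{proof}
Continuation maps are triangular with respect to the summands of $\cL$, so it suffices to treat their diagonal terms, which count unpunctured strips. A generic path of Floer data has finitely many chords at each time. Hence (1) follows from the argument for (2), with $l=0$, $\eta=\infty$, and arbitrary Floer data.

Join the almost complex structures by a path as well. Continuation maps compose up to homotopy. So it suffices to show, for each $z$, that continuation between any two regular data sufficiently close to those at $z$ is simple. Take two sequences of regular data converging to those at $z$. Choose positive $\theta_\nu\to0$ bounding the $C^0$-distance between their Hamiltonians. The differentials, the two continuation maps, and the two homotopies raise action by $O(\theta)$ and preserve the sublevel complexes.

A curve lowering action by at most $a\theta$ has energy tending to zero. Apply Lemma \ref{lem:line} with $\kappa\to0$. By Arzel\`a--Ascoli, the good slices are uniformly close to the finitely many chords of $H^z$. Distinct chords are disjoint at each time. So $w(\cdot,t_0)$ stays close to $\gamma(t_0)$ for a single chord $\gamma$, and the radius tends to zero. All the maps are therefore $\theta$-local, and Proposition \ref{prop:T} applies to the cone of the continuation map.
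\end{proof}

\section{Simple isomorphisms in Liouville manifolds}

Keep the notation of Section \ref{ssec:setup}, and assume that $\cL$ is a zero object. We construct data satisfying Proposition \ref{prop:criterion}.

The cohomological unit of $\cL$ has a triangular representative $e$ whose diagonal entries are the unit cocycles $e_i$ of the $L_i$. Indeed, this is clear in a strictly unital model, and passing to that model is a quasi-isomorphism on triangular endomorphisms. Since $\cL$ is zero, $e=\mu^1_{Tw}(\xi)$ for some $\xi$. Fix $e$ and $\xi$. Also fix the perturbations $P$ for the finitely many types of curves used below.

\subsection{Choice of Hamiltonians}

Choose a smooth map $\phi\colon X\to\R^l$ which is supported in $\operatorname{int}X_1$, embeds a neighborhood of $X_0$, and has $|\phi|<1/4$. We regard it as a map to $T$. Choose a smooth function $\rho\colon[0,\infty)\to[0,1]$ with $\rho(0)=0$, with $\rho'>0$ on $[0,1)$, and with $\rho=1$ on $[1,\infty)$. For large $\nu$, put $r=1/\nu$, $c=r^3$, $\eta=c/2$, and
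\[
H^z=c\,\beta(t)\,\rho\bigl(|q-z\phi(x)|^2/r^2\bigr)\quad(0\le z\le1),\qquad H=H^1 .
\]

\begin{lemma}\label{lem:chords}
For large $\nu$, every flow line $[0,1]\to W$ of $H^z$ with $p(0)=p(1)=0$ is constant. It satisfies either $q=z\phi(x)$ or $|q-z\phi(x)|\ge r$. Chords of the first kind are nondegenerate.
\end{lemma}

\begin{proof}
Along the flow, $q$ and the value of $\rho$ are constant. Put $y=q-z\phi(x)$. If $|y|\ge r$ at some time, the vector field vanishes there. Otherwise $|y|$ is constant and $\rho'>0$, so $p(0)=p(1)$ gives $\int\beta y\,dt=0$. But
\[
|\dot y|\le bcr^{-2}|y|=br|y| .
\]
If $y\ne0$ and $br<1$, this implies $\langle y(t),y(0)\rangle>0$ for all $t$, a contradiction. So $y=0$ and the flow line is constant.

The same argument for the linearized flow shows that a tangent vector to the space of chords is constant and has $dy=0$. Its $X$-component lies in $T_xN\cap T_xL_i=0$, so the vector vanishes.
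\end{proof}

Given $0<\epsilon\le1$, transport the branes, the data of $\cF(X;R)$, and $P$ by the Liouville flow at time $\log\epsilon$. This leaves the category and the based complex $\uCF(N,\cL)$ unchanged. The branes remain in $X_0$, while their primitives, the actions of inputs, and $\operatorname{curv}(P)$ are multiplied by $\epsilon$. In particular, the right side of \eqref{eq:drop} becomes $-\epsilon$. We do \emph{not} transport $J_0$, $\phi$ or $H$, and we choose $J$ after rescaling.

Choose $0<\kappa\le r^4$ so small that, after rescaling by $\epsilon=\kappa^3$, the following holds:
\begin{enumerate}
\item[(G1)] No path of $H$-defect at most $\kappa$ has action in $[c/4,3c/4]$.
\end{enumerate}
This is possible. Otherwise, letting $\kappa\to0$ with $\nu$ fixed, we get paths starting in $X_0\times T$ which subconverge in $W^{1,2}$ to a flow line as in Lemma \ref{lem:chords}. The primitives tend to zero, so the actions tend to $0$ or $c$.

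We keep the notation $N,\cL$ for the rescaled objects, and set $C=\uCF^{\le2c/3}(H)$. Its generators are the points $(x,\phi(x),0)$ with $x\in N\cap L_i$. Their actions have absolute value at most $b\epsilon$.

\begin{lemma}\label{lem:destabilize}
Up to a shift, $C$ is simple homotopy equivalent to $\uCF(N,\cL)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chords}, the family $H^z$ satisfies Lemma \ref{lem:invariance}(2) at level $2c/3$; the chords of the second kind have action at least $c-b\epsilon$. The Hamiltonian $H^0$ is independent of $x$, so we may use split almost complex structures. Then $v$ is a Floer strip from the nondegenerate chord $q=0$ to itself, and is therefore constant and regular. What remains is the complex $\uCF(N,\cL)$, for some choice of data. Apply Lemma \ref{lem:invariance}(1).
\end{proof}

Next choose $0<r'\le r$, less than a tenth of the distance between any two distinct points $(x,\phi(x),0)$ above. By the same compactness argument, now with the branes fixed, there is $0<\kappa'\le\min(\kappa,r'^2)$ such that:
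\begin{enumerate}
\item[(G2)] Every path of $H$-defect at most $\kappa'$ and action at most $3c/4$ stays within $r'$ of one of these points.
\end{enumerate}
Put $\theta=\min(\kappa'^3,\epsilon^2)$.

We now insert walls. Choose an even $M\ge1/r$. Let $\sigma\colon\R/\Z\to\R/\Z$ be $C^0$-close to the identity and constant near each point $n/M$. Let $g\colon\R/\Z\to\R$ be $C^1$-small, with $g'=(-1)^n\mu$ near $n/M$ for some $\mu>0$. Define
\[
H'=H\bigl(t,x,\sigma(q_1),\dots,\sigma(q_l)\bigr)+\beta(t)\sum_ig(q_i)+H'' .
\]
Here $H''$ is a small admissible perturbation, supported away from the walls, which makes all chords nondegenerate. Perturbations independent of $p$ suffice, because the $q$-directions are tangent to the boundary conditions. We make these choices so that $\|H'-H\|_{C^0}\le\theta$, so that $\sigma$ moves points of $T$ by less than $r$, and so that the last two terms have total $C^1$-norm at most $\theta$. Choose $J$ so that $(H',J)$ is walled, and set $D=\uCF^{\le2c/3}(H')$.

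For large $\nu$ we have one further property.
\begin{enumerate}
\item[(G3)] For either $H$ or $H'$, let a path have defect at most $\kappa$ and action at most $3c/4$. Then its $X$-component has length at most $r$, and $|q-\phi(x)|\le3r$ along it.
\end{enumerate}
Indeed, its $x$- and $q$-components have length at most $bc/r+\kappa\le br^2$. If $|q-\phi(x)|>3r$ somewhere, then $|q-\phi(x)|>2r$ everywhere. Along the path, the Hamiltonian is then $c\beta(t)$ up to a $C^1$-error $\theta$. So the whole path has length at most $b\kappa$, and its action is at least $c-b\kappa>3c/4$.

\subsection{The operations}

Interpolating between $H$ and $H'$ gives continuation maps $\iota\colon C\to D$ and $\pi\colon D^{\le\eta}\to C$. Stretching a neck gives homotopies $h,h'$ with
\[
1-\iota\pi=[d,h],\qquad 1-\pi\iota=[d,h'] .
\]
We use convex combinations of $H$ and $H'$ with at most two transition intervals, and walled data on the remaining intervals where the Hamiltonian is $H'$. All these curves may have punctures carrying $\delta_\cL$. By \eqref{eq:energy} and \eqref{eq:drop}, the four maps raise action by at most $b\theta$, and a curve with punctures lowers it by at least $\epsilon-b\theta$. In particular, no breaking occurs at the degenerate chords of $H$, whose actions are near $c$.

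We construct $k$ using only walled curves for $H'$. Inserting $e$ together with copies of $\delta_\cL$ gives, with the usual signs, a chain map $U$. Inserting $\xi$ instead gives $k_0$ with $U=[d,k_0]$. The map $U$ is triangular, and its $i$th diagonal entry is multiplication by $e_i$. That entry is homotopic to the identity: glue the half-plane defining $e_i$ into the puncture, and deform the resulting perturbation $P$ to zero. Let $k_1$ be the direct sum of these diagonal homotopies. Then
\[
[d,k_0+k_1]=1-V
\]
for a strictly triangular chain map $V$. Hence
\begin{equation}\label{eq:k}
k=(k_0+k_1)(1+V+\dots+V^{m-1})\quad\text{satisfies}\quad[d,k]=1 .
\end{equation}
By \eqref{eq:energy}, each of these operations raises action by at most $b\epsilon$. So \eqref{eq:k} defines a map $D^{\le\eta}\to D$ for large $\nu$.

\subsection{Control}

\begin{proposition}\label{prop:control}
Fix $a>0$. For large $\nu$, a curve whose input has action at most $2c/3$ has radius at most $br$ in each of the following cases.
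\begin{enumerate}
\item It contributes to $d_D$, $k_0$ or $k_1$, and lowers action by at most $a\epsilon$.
\item It contributes to $h$, and both of its ends have action within $a\epsilon$ of $\eta$.
\item It contributes to $d_C$, $\iota$, $\pi$, $h$ or $h'$, and lowers action by at most $a\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
In cases (1) and (2), we have $E(w)\le(2a+b)\epsilon\le\kappa^2$. In case (3) there are no punctures, because $(a+b)\theta<\epsilon$, and so $E(w)\le(a+b)\theta\le\kappa'^2$. Define good slices using $\kappa$ in the first two cases and $\kappa'$ in the third. Let $t_0$ be given by Lemma \ref{lem:line}. Over the bad set, the line $w(\cdot,t_0)$ has total length at most $r$, and at most $r'$ in case (3).

Apply \eqref{eq:energy} on either side of a slice outside $I$. It shows that the action of the slice lies in
\[
[\cA(\gamma_-)-b\epsilon,\ \cA(\gamma_+)+b\epsilon].
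\]
In particular, this action is at most $3c/4$.

\emph{Step 1: the line $q(\cdot,t_0)$ has diameter at most $br$.} The transition intervals and their $2$-neighborhoods are bad, so they contribute at most $r$. The complement of the transition intervals consists of at most three intervals. On each, either the data are walled or the Hamiltonian is $H$.

Consider a walled interval of length greater than $2$. Since $X_{H'}$ has no $q$-component, $|\partial_tq|^2$ is bounded by a constant times the energy density. So within distance $1$ of each finite endpoint there is a slice on which $q$ oscillates by at most $b\sqrt{E(w)}\le r$. Lemma \ref{lem:walls} bounds the oscillation between these slices.

Now consider an interval on which the Hamiltonian is $H$. This does not occur in case (1). In case (2), its slices outside $I$ have action in $[c/4,3c/4]$. By (G1) the whole interval is bad, and it contributes at most $r$. In case (3), either the whole interval is bad, or (G2) and the length bound show that the line stays within $2r'$ of the finite set of generators of $C$. By the choice of $r'$, it then stays within $2r'$ of a single one. This completes Step 1.

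\emph{Step 2: the line $u(\cdot,t_0)$ has diameter at most $br$.} At a good value of $s$, property (G3) shows that $u(s,t_0)$ is within $r$ of $X_0$, and that $|q-\phi(u)|\le3r$ there. Every bad value is joined to a good one through bad values, over which the line has length at most $r$. So both bounds hold for all $s$, with $br$ on the right. By Step 1, $\phi(u(\cdot,t_0))$ has diameter at most $br$. Since $\phi$ embeds a neighborhood of $X_0$, the same holds for $u(\cdot,t_0)$.

By (G3), the $X$-components of the two end chords have length at most $r$. Together with the line, they lie in an evenly covered ball of radius $br$. Lifting to $\widetilde X$ gives the bound on the radius.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a Liouville manifold, and let $\cL$ be a twisted complex over $\cF(X;R)$ which is a zero object. For every twisted complex $\cN$, the complexes $\uCF(\cN,\cL)$ and $\uCF(\cL,\cN)$ are contractible and have zero torsion in $\Wh_R(\pi_1X)$. Consequently, every isomorphism of twisted complexes is simple.
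\end{thm}

\begin{proof}
Consider $\uCF(\cN,\cL)$; the other complex is treated by exchanging the two sides of the strip. Filtering by the summands of $\cN$, we may assume that $\cN$ is a brane $N$. By Lemma \ref{lem:invariance}(1), we may assume that $N$ is transverse to the summands of $\cL$.

Make the above choices for each large $\nu$. Then $\theta\le\epsilon$ and $\epsilon/\eta\to0$, and the generators of $C$ have action at most $\eta/2$. Since $r\to0$, case (3) of Proposition \ref{prop:control} gives hypothesis (1) of Proposition \ref{prop:criterion}. Case (2) gives hypothesis (3). Case (1) shows that $d_D,k_0,k_1$ are $\epsilon$-local. By \eqref{eq:k}, the map $k$ is a fixed polynomial in these, so hypothesis (2) holds as well.

Thus $C$ is contractible with zero torsion for large $\nu$. By Lemma \ref{lem:destabilize}, so is $\uCF(N,\cL)$. For the last assertion, take $\cL$ to be the cone of the isomorphism.
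\end{proof}

\section{Applications}

\subsection{Reidemeister torsion and lens spaces}

For a brane $K$, let $C_*(K;\Lambda)$ be the based cellular chain complex of its preimage in $\widetilde X$, with coefficients in $R$. Let $i_K\colon C_*(K;\Lambda)\to C_*(X;\Lambda)$ be the map induced by inclusion.

\begin{proposition}\label{prop:chains}
If $K$ and $L$ are isomorphic in $\cF(X;R)$, there is a simple homotopy equivalence of $\Z/2$-graded complexes $\Theta\colon C_*(K;\Lambda)\to C_*(L;\Lambda)$ with $i_L\Theta\simeq\pm i_K$.
\end{proposition}

\begin{proof}
For Floer data given by a small Morse function, $\uCF(K,K)$ is a lifted Morse complex. Together with Lemma \ref{lem:invariance}, this gives a simple identification of $\uCF(K,K)$ with $C_{\dim K-*}(K;\Lambda)$, and likewise for $L$. Let $\alpha\colon K\to L$ be an isomorphism with inverse $\alpha'$. By Theorem \ref{thm:main}, the composite
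\[
\Theta\colon\uCF(K,K)\xrightarrow{\mu^2(\alpha,\cdot)}\uCF(K,L)\xrightarrow{\mu^2(\cdot,\alpha')}\uCF(L,L)
\]
is simple.

The relation with the inclusions is proved as in \cite[Proposition 5.2]{AK} and \cite[Section 5.3]{Kim}. We recall the argument, which uses neither an integer grading nor a Weinstein structure. The map $i_K$ counts discs with one input, evaluated at an interior marked point. Consider discs with inputs $y\in\uCF(K,K)$, $\alpha$ and $\alpha'$, and with one interior point. Transport coefficients along a path from $y$ to that point. Moving the point from the boundary arc on $L$ to a boundary arc on $K$ gives a homotopy, up to sign, between $i_L\Theta(y)$ and $i_K\mu^2(\mu^2(\alpha',\alpha),y)$. Finally, $\mu^2(\alpha',\alpha)$ represents the unit.
\end{proof}

In particular, for $R=\Z$ and any character $\chi\colon\pi_1X\to\C^\times$, the Reidemeister torsion of $K$ is defined exactly when that of $L$ is. The two then agree in $\C^\times/\pm\chi(\pi_1X)$. For lens spaces, rational coefficients are enough.

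\begin{thm}\label{thm:lens}
Let $K,L\subset X$ be branes diffeomorphic to lens spaces, whose inclusions induce isomorphisms on fundamental groups. If they are isomorphic in $\cF(X;\Q)$, then they are diffeomorphic.
\end{thm}

\begin{proof}
Here $G$ is cyclic, of order $p$ say. For a character $\chi\ne1$, the torsions of $K$ and $L$ are $\prod_j(\chi(g_j)-1)$ and $\prod_j(\chi(g_j')-1)$, for certain generators $g_j,g_j'$ of $G$ \cite[Section 12]{Milnor}. Proposition \ref{prop:chains} gives $a\in\Q^\times$ and $g\in G$, independent of $\chi$, such that
\[
\prod_j(\chi(g_j)-1)=a\,\chi(g)\prod_j(\chi(g'_j)-1).
\]
For every generator $g_0$, we have $\prod_{\chi\ne1}|\chi(g_0)-1|=p$. Multiplying over all $\chi\neq1$ therefore gives $a=\pm1$. So the Reidemeister torsions agree up to $\pm G$, and the classification of lens spaces \cite[Section 12]{Milnor} applies.
\end{proof}

\subsection{Simple homotopy types of closed Lagrangians}

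\begin{thm}\label{thm:she}
Let $K$ and $L$ be connected branes which are isomorphic in $\cF(X;\Z)$, and suppose that $L\hookrightarrow X$ is a homotopy equivalence. Then $f\colon K\hookrightarrow X\simeq L$ induces a simple homotopy equivalence of chain complexes over $\Z[\pi_1X]$. On fundamental groups, $f$ is surjective with perfect kernel. If it is injective, then $f$ is a simple homotopy equivalence of spaces.
\end{thm}

\begin{proof}
By Proposition \ref{prop:chains}, $f_*=i_L^{-1}i_K$ is homotopic to $\pm\Theta$ as a $\Z/2$-graded map. So $f_*$ is a quasi-isomorphism with zero torsion. In particular, the preimage $\widetilde K\subset\widetilde X$ has the homology of the simply connected space $\widetilde L$. Thus $\widetilde K$ is connected and has perfect fundamental group, and this group is the kernel in question. If it is trivial, $f$ is a homotopy equivalence by Whitehead's theorem, and its torsion is zero.
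\end{proof}

Injectivity is automatic if $\pi_1K$ has no nontrivial perfect subgroup, for instance if it is solvable.

\subsection{Finiteness obstructions and noncompact Lagrangians}

\begin{corollary}\label{cor:wall}
Suppose that $c_1(X)=0$, and work with graded branes over $\Z$. Let $\cN,\cL$ be twisted complexes, and let $\varpi\in H^0\hom(\cL,\cL)$ be idempotent. The homotopy summand of $\uCF(\cN,\cL)$ defined by $\varpi$ has zero finiteness obstruction in $\widetilde K_0(\Z[G])$.
\end{corollary}

\begin{proof}
Let $o\in K_0(\Z[G])$ be the class of this summand. Over $R=\Z[z^{\pm1}]$, the element $1-\varpi+z\varpi$ is an automorphism of $\cL$. Up to sign, its torsion in $K_1(\Z[G][z^{\pm1}])$ is the image of $o$ under the Bass--Heller--Swan split injection \cite{BHS}. By Theorem \ref{thm:main}, this torsion is the class of a unit $\pm z^ng$. The splitting sends that class to $n[\Z[G]]$.
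\end{proof}

\begin{remark}\label{rem:wrapped}
Theorem \ref{thm:intro-main} fails for isomorphisms in the wrapped Fukaya category, even when they are tested against a closed brane. Let $Q=L(5,1)$, and let $F$ be a cotangent fiber in $T^*Q$. The complex $\uCF(Q,F)$ is free of rank one over $\Z[\Z/5]$. By \cite{Abouzaid}, the action on this module identifies $HW^0(F,F)$ with $\Z[\Z/5]$. If $g$ generates $\Z/5$, the unit $g+g^{-1}-1$ is nonzero in $\Wh(\Z/5)$ \cite[Section 6]{Milnor}. It therefore defines an automorphism of $F$ which is not simple.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abouzaid} M. Abouzaid, \emph{On the wrapped Fukaya category and based loops}, J. Symplectic Geom. 10 (2012).

\bibitem{AK} M. Abouzaid and T. Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem{AIS} D. \'Alvarez-Gavela, K. Igusa and M. Sullivan, \emph{Legendrian and Lagrangian higher torsion}, arXiv:2603.28007.

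\bibitem{Bartels} A. Bartels, \emph{On proofs of the Farrell--Jones conjecture}, in Topology and Geometric Group Theory, Springer, 2016; arXiv:1210.1044.

\bibitem{BL} A. Bartels and W. L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012).

\bibitem{BHS} H. Bass, A. Heller and R. Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'ES 22 (1964).

\bibitem{BC} P. Biran and O. Cornea, \emph{Lagrangian cobordism. I}, J. Amer. Math. Soc. 26 (2013).

\bibitem{BCS} P. Biran, O. Cornea and E. Shelukhin, \emph{Lagrangian shadows and triangulated categories}, Ast\'erisque 426 (2021).

\bibitem{BO} F. Bourgeois and A. Oancea, \emph{Fredholm theory and transversality for the parametrized and for the $S^1$-invariant symplectic action}, J. Eur. Math. Soc. 12 (2010).

\bibitem{CP} S. Courte and N. Porcelli, \emph{On the parametrised Whitehead torsion of families of nearby Lagrangian submanifolds}, arXiv:2506.06110.

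\bibitem{Ferry} S. Ferry, \emph{The homeomorphism group of a compact Hilbert cube manifold is an ANR}, Ann. of Math. 106 (1977).

\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).

\bibitem{GP} E. Giroux and J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).

\bibitem{Kim} Y. Kim, \emph{Simple homotopy theory for Fukaya categories}, arXiv:2509.05856.

\bibitem{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).

\bibitem{McDuff} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{Milnor} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem{NS} D. Nadler and V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

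\bibitem{Quinn} F. Quinn, \emph{Ends of maps, I}, Ann. of Math. 110 (1979).

\bibitem{Seidel} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Sullivan} M. Sullivan, \emph{$K$-theoretic invariants for Floer homology}, Geom. Funct. Anal. 12 (2002).

\end{thebibliography}

\end{document}
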